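\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title{The Bayer--Macr\`i--Toda Inequality\\ for Universally Semistable Objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
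\maketitle

\begin{abstract}
We prove the inequality conjectured by Bayer, Macr\`i, and Toda, with no correction term and on every smooth complex projective threefold, for objects that remain tilt semistable as Higgs complexes on all alterations. Thus every counterexample to the conjecture has a destabilizing subobject on some alteration. The main step describes, in characteristic zero, the limit as $p\to\infty$ of the tilt Harder--Narasimhan polygons of Frobenius pull-backs.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Li, Liu, Perry, and Zhao \cite{LLPZ} recently proved that the conjectural inequality of Bayer, Macr\`i, and Toda \cite{BMT} holds up to an error depending on the variety. In this paper we identify the source of the error, and obtain a form of the inequality in which no invariant of the variety appears.

Let $X$ be a smooth complex projective threefold with an ample divisor $H$, and fix real numbers $\alpha>0$ and $\beta$. We write $v_i=H^{3-i}\cdot\ch_i^\beta/H^3$, where $\ch^\beta=e^{-\beta H}\ch$. Tilt stability is defined on the heart $\Coh^\beta(X)$ by the slope
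\[
\nu_{\alpha,\beta}=\frac{v_2-\frac{\alpha^2}{2}v_0}{v_1}.
\]
The conjecture of \cite{BMT} asserts that $v_3\le\frac{\alpha^2}{6}v_1$ for stable objects of slope zero. It is false \cite{Sch17,MS19}. Bernardara, Macr\`i, Schmidt, and Zhao \cite{BMSZ} proved it on anticanonically polarized Fano threefolds after adding a term $\Gamma\cdot\ch_1^\beta$, and asked whether such a cycle $\Gamma$ always exists. Following Li's construction of stability conditions on all projective manifolds \cite{Li26}, this question was answered positively in \cite{LLPZ}; see also \cite{OAI,Rek} for large $\alpha$.

The classical Bogomolov inequality needs no correction. Slope semistability also has a property that tilt semistability lacks: it persists on finite covers, and in the category of Higgs sheaves. We call $E$ \emph{universally semistable} if there is no alteration $f\colon Y\to X$ on which $f^*E$ is destabilized by a complex of nilpotent logarithmic Higgs sheaves. The precise formulation is Definition \ref{def:universal}. Our main theorem says that the original conjecture holds for such objects.

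\begin{thm}\label{thm:main}
Let $E\in\Coh^\beta(X)$ be universally $\nu_{\alpha,\beta}$-semistable. Then
\[
Q_{\alpha,\beta}(E):=\alpha^2\,(v_1^2-2v_0v_2)+4v_2^2-6v_1v_3\ \ge\ 0 .
\]
In particular, if $\nu_{\alpha,\beta}(E)=0$, then
\[
\ch_3^\beta(E)\le\frac{\alpha^2}{6}\,H^2\cdot\ch_1^\beta(E).
\]
\end{thm}

There is also a statement with no semistability assumption. For $u\in\R$ set
\[
\ell_u=v_2-\tfrac{\alpha^2}{2}v_0-u\,v_1,\qquad \delta_E(u)=\sup_F\ \ell_u(F),
\]
where $F$ runs over the Higgs subobjects of $E$ on all alterations. If only subobjects on $X$ were allowed, the second derivative of $\delta_E$ would record the slopes of the Harder--Narasimhan factors of $E$, weighted by $v_1$.

\begin{thm}\label{thm:measure}
Let $E\in\Coh^\beta(X)$ be a nonzero object whose Harder--Narasimhan factors have finite slope. There is a unique compactly supported positive measure $m_E$ on $\R$ with $\delta_E(u)=\int(t-u)_+\,dm_E(t)$. It has mass $v_1(E)$ and barycenter $\nu_{\alpha,\beta}(E)$, and
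\[
v_3(E)\le\frac{\alpha^2}{6}\,v_1(E)+\frac13\int\Big(t^2+|t|\sqrt{\alpha^2+t^2}\Big)\,dm_E(t).
\]
\end{thm}

Both results follow from a comparison with positive characteristic. Spread out $X$, $H$, and $E$ over a finitely generated subring $R\subset\C$. Let $s$ be a general closed point of $\operatorname{Spec}R$, of characteristic $p$, and let $E_j$ be the Harder--Narasimhan factors of $\Fr^*E_{\bar s}$ for $\nu_{p\alpha,p\beta}$. Let $m_s$ be the measure with mass $H^2\cdot\ch_1^{p\beta}(E_j)/(pH^3)$ at the point $\nu_{p\alpha,p\beta}(E_j)/p$.

\begin{thm}\label{thm:frobenius}
Let $E$ be as in Theorem \ref{thm:measure}. Then $m_s$ converges weakly to $m_E$ along every sequence of closed points that eventually leaves each proper closed subset of $\operatorname{Spec}R$.
\end{thm}

The closest earlier work is \cite{LLPZ}, where the slopes of the factors $E_j$ are bounded in terms of $X$ and an inequality in characteristic $p$ is applied to each factor. Our last step follows the same plan. The new point is Theorem \ref{thm:frobenius}, which determines the limiting distribution of these slopes. For vector bundles on curves the analogous limit is the ordinary Harder--Narasimhan polygon \cite{Tri}. The use of the canonical connection to study Frobenius instability goes back to Shepherd-Barron \cite{SB}, and the use of the Cartier transform for Bogomolov inequalities to Langer \cite{Lan15}.

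On homogeneous threefolds every semistable object of finite slope is universally semistable (Proposition \ref{prop:homogeneous}). In general the hypothesis is strictly stronger, as the counterexamples force it to be. In particular, our results do not replace the bound of \cite{LLPZ}, and they do not give the application to Fujita's conjecture proposed in \cite{BBMT}.

Section \ref{sec:background} contains the definitions. The two inequalities that make up Theorem \ref{thm:frobenius} are proved in Sections \ref{sec:reduction} and \ref{sec:lifting}. We deduce the three theorems in Section \ref{sec:main}, and give examples in Section \ref{sec:examples}.

\subsection*{Notation}
\begin{center}
\begin{tabular}{r l}
$H$ & the polarization, and its pull-back to any alteration\\
$\mu$ & the slope $H^2\cdot\ch_1/(H^3\cdot\ch_0)$\\
$\mu_{\max},\mu_{\min}$ & the extremal slopes of a sheaf modulo its torsion\\
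$\cH^i(E)$ & the cohomology sheaves of a complex $E$\\
$\Fr$ & the absolute Frobenius morphism\\
$K_f,\ \omega_f$ & the relative canonical class and bundle of a morphism $f$
\end{tabular}
\end{center}
All statements are compatible with rescaling $H$, so we assume that $H$ is very ample.

\section{Background on tilt stability and Higgs sheaves}\label{sec:background}

The heart $\Coh^\beta(X)$ consists of the complexes $E$ in degrees $-1$ and $0$ such that $\cH^{-1}(E)$ is torsion free with $\mu_{\max}\le\beta$, and $\mu_{\min}(\cH^0(E))>\beta$. We need the basic theory in every characteristic. It is due to \cite{BMT,BMS,Kos,LM}, and we quote it from \cite[Section 2.2]{LLPZ}.

\begin{thm}\label{thm:tilt}
Let $(X,H)$ be a smooth polarized threefold over an algebraically closed field. There is $\epsilon\ge0$, which can be chosen uniformly for the general reductions of a given complex threefold, with the following properties.
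\begin{enumerate}
\item A slope semistable torsion free sheaf of rank $r$ satisfies $H\cdot(\ch_1^2-2r\ch_2)\ge-\epsilon r^2H^3$.
\item If $\alpha>\sqrt\epsilon$, then $\nu_{\alpha,\beta}$ is a weak stability condition with Harder--Narasimhan filtrations.
\item Let $E$ be $\nu_{\alpha,\beta}$-semistable of finite slope $t$. Then $E$ is semistable, of slope $\beta+t-\beta'$, at each point $(\alpha',\beta')$ with $\alpha'>\sqrt\epsilon$ on the circle $\alpha'^2+(\beta'-\beta-t)^2=\alpha^2+t^2$.
\item For $E$ as in (3) and $\rho=\sqrt{\alpha^2-\epsilon+t^2}$, we have $\mu_{\max}(\cH^{-1}(E))\le\beta+t-\rho$ and $\mu_{\min}(\cH^0(E))\ge\beta+t+\rho$.
\end{enumerate}
\end{thm}

The only inequality for $\ch_3$ that we use is the one on $\P^3$. There the Bogomolov inequality holds in every characteristic \cite{Lan04}, and so does Macr\`i's theorem \cite{Mac}; see \cite{MS20}.

\begin{thm}\label{thm:P3}
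On $\P^3$, over any algebraically closed field, one can take $\epsilon=0$. Every $\nu_{\alpha,\beta}$-semistable object satisfies $v_1^2\ge 2v_0v_2$ and $Q_{\alpha,\beta}\ge0$.
\end{thm}

From now on, $E\in\Coh^\beta(X)$ is a nonzero object over $\C$ whose Harder--Narasimhan factors have finite slope. Truncating a locally free resolution gives a presentation
\[
E\cong[A\xrightarrow{\,d\,}B]
\]
with $B$ locally free in degree $0$ and $A$ torsion free. If $T$ is a sheaf of dimension at most one, then $\Hom(T,E)=0$, and hence $\Ext^1(T,A)=0$. Thus $A$ is reflexive. A \emph{factorization} of $d$ is a torsion free sheaf $M$ with maps $A\xrightarrow{a}M\xrightarrow{b}B$ such that $ba=d$.

\begin{lem}\label{lem:factorization}
The exact sequences $0\to F\to E\to G\to0$ in $\Coh^\beta(X)$ are those of the form $F=[A\to M]$, $G=[M\to B]$, for a factorization with $\mu_{\max}(\ker b)\le\beta<\mu_{\min}(\coker a)$. If $G$ has no subobject of infinite slope, then $M$ is reflexive.
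\end{lem}

\begin{proof}
Given a sequence, let $M[1]$ be the cone of $B\to E\to G$. Since $B\to\cH^0(G)$ is surjective, $M$ is an extension of a subsheaf of $B$ by $\cH^{-1}(G)$. The octahedral axiom gives $a$. Conversely, for any factorization, $\ker a\subset\cH^{-1}(E)$, and $\coker b$ is a quotient of $\cH^0(E)$. So the two slope conditions place $F$ and $G$ in the heart. Reflexivity is proved as for $A$.
\end{proof}

An \emph{alteration} is a generically finite surjective morphism $f\colon Y\to X$ from a smooth projective variety. We define $\mu$ and $v_i$ on $Y$ by the same formulas as on $X$, so that they are preserved by pull-back. The symbol $X^\circ$ denotes the complement of a finite subset of $X$, which we enlarge whenever convenient, and $Y^\circ=f^{-1}(X^\circ)$. The numbers $v_0,v_1,v_2$ of a sheaf on $Y$ depend only on its restriction to $Y^\circ$. Slopes depend only on its restriction to the complement of the $f$-exceptional divisors.

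Let $D\subset Y$ be a simple normal crossing divisor. A \emph{Higgs sheaf} will always mean a coherent sheaf $M$ with a nilpotent map $\theta\colon M\to M\otimes\Omega_Y(\log D)$ such that $\theta\wedge\theta=0$. Ordinary sheaves carry the field $\theta=0$. Lemma \ref{lem:factorization} suggests the following definition.

\begin{defn}\label{def:universal}
A \emph{Higgs subobject} of $E$ on $Y$ is a complex $F=[f^*A\to M]$, given by a Higgs bundle $M$ on $Y^\circ$ (for some $D$) and morphisms of Higgs sheaves
\[
f^*A\xrightarrow{\,a\,}M\xrightarrow{\,b\,}f^*B,\qquad ba=f^*d.
\]
We require that all nonzero Higgs subsheaves of $\ker b$ have slope $\le\beta$, and that all nonzero torsion free Higgs quotients of $\coker a$ have slope $>\beta$. We let $\delta_E(u)$ be the supremum of $\ell_u(F)=\ell_u(M)-\ell_u(A)$ over all $Y$ and $F$. The object $E$ is \emph{universally semistable} if $\delta_E(\nu_{\alpha,\beta}(E))=0$.
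\end{defn}

We work with a fixed presentation. Theorem \ref{thm:frobenius} will show that $\delta_E$ does not depend on it. Higgs sheaves enter through the Cartier transform \cite{OV,Sche}; see also \cite[Section 1.1]{Lan19}.

\begin{thm}\label{thm:cartier}
Let $(Y,D)$ be a smooth variety with a simple normal crossing divisor over an algebraically closed field $k$ of characteristic $p$, with a lift to $W_2(k)$. There is an exact equivalence $C^{-1}$ from Higgs bundles of rank less than $p$ to flat logarithmic connections of rank less than $p$ with nilpotent residues and nilpotent $p$-curvature. It commutes with restriction to open subsets, and sends $(N,0)$ to $\Fr^*N$ with its canonical connection. The classes of $C^{-1}(N,\theta)$ and $\Fr^*N$ in the Grothendieck group agree.
\end{thm}

\section{Reduction modulo $p$}\label{sec:reduction}

In this section we show that every Higgs subobject of $E$ gives a lower bound for the instability of $\Fr^*E$.

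\subsection{Conventions}

Fix a sequence of closed points as in Theorem \ref{thm:frobenius}, and let $k_n$ be the algebraic closures of their residue fields. Fix a nonprincipal ultrafilter on the set of indices. The words ``almost all'' and ``$\lim$'' refer to this ultrafilter. The ultraproduct of the $k_n$ contains $R$, is algebraically closed, and has the cardinality of the continuum. We identify it with $\C$ over $R$.

Every finitely generated subring of $\C$ then maps to almost all $k_n$. So each variety, sheaf, or morphism over $\C$ has a reduction over almost all $k_n$. We denote it by the same letter and call it \emph{fixed}. Conversely, a sequence of $k_n$-points of a scheme of finite type defines a $\C$-point. Thus a sequence of sheaves or divisors lying in a bounded family is fixed, and so is any sequence of morphisms between two fixed sheaves. A fixed pair $(Y,D)$ is defined over a smooth $\mathbb Z$-algebra, so its reductions lift to $W_2(k_n)$.

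We suppress $n$ and write $p$ for the characteristic. All assertions are made for almost all $n$. The constants $C$ and those implied by $O(\cdot)$ may depend on fixed data, but not on $n$.

Put $\hat E=\Fr^*E=[\hat A\to\hat B]$. On the reduction of $X$, or of an alteration, we use the rescaled invariants
\[
\hat v_i=\frac{H^{3-i}\cdot\ch_i^{p\beta}}{p^iH^3},\qquad \hat\mu=\frac{\mu}{p},\qquad \hat\ell_u=\hat v_2-\tfrac{\alpha^2}{2}\hat v_0-u\,\hat v_1 .
\]
Thus $\hat v(\Fr^*N)=v(N)$. Let $\cA=\Coh^{p\beta}(X)$, with tilt slope $\nu_{p\alpha,p\beta}/p$. We write $\cA(\ge u)$, $\cA(\le u)$, and so on for the objects with Harder--Narasimhan slopes in the given range. Numbers $u$ may vary with $n$, but always lie in a fixed bounded interval. By Theorem \ref{thm:tilt}(4) there is a constant $\eta>0$ with
\begin{equation}\label{eq:margin}
\hat\mu_{\min}(\cH^0(F))\ge\beta+\eta\ \text{ for }F\in\cA(\ge u),\qquad
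\hat\mu_{\max}(\cH^{-1}(G))\le\beta-\eta\ \text{ for }G\in\cA(\le u).
\end{equation}
An object $W$ satisfying both of these inequalities has
\begin{equation}\label{eq:rank}
\hat v_1(W)\ge\eta\,\big(\rk\cH^0(W)+\rk\cH^{-1}(W)\big).
\end{equation}
A fixed vector bundle $V$ embeds in some $\OO(k)^{\oplus N}$. Hence, for $F$ and $G$ as in \eqref{eq:margin},
\begin{equation}\label{eq:negative}
\Hom(F,G\otimes V[-1])=\Hom(\cH^0(F),\cH^{-1}(G)\otimes V)=0 .
\end{equation}

\subsection{Estimates for slopes}

\begin{lem}\label{lem:slopes}
Let $f\colon Y\to X$ and $D$ be fixed.
\begin{enumerate}
\item Pull-back by $f$ preserves $\mu_{\max}$ and $\mu_{\min}$. For any sheaf $N$ on $Y$ we have $\mu_{\max}(f_*N)\le\mu_{\max}(N)$ and $\mu_{\min}(f_*N)\ge\mu_{\min}(N)-C$.
\item Let $N$ be torsion free of bounded rank, with a logarithmic connection or a Higgs field. Then $N$ has an invariant subsheaf of slope at least $\mu_{\max}(N)-C$, and an invariant quotient of slope at most $\mu_{\min}(N)+C$.
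\item Let $N$ be a torsion free Higgs sheaf over $\C$ whose Higgs subsheaves have slope at most $c$. Then $\hat\mu_{\max}(C^{-1}N)\le c+O(1/p)$. The dual statement holds for quotients.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the map $f$ is separable, so it preserves slope semistability. The inequalities follow from the two adjunctions for $f_*$ over the locus where $f$ is finite.

For (2), embed $\Omega_Y(\log D)$ in a sum of copies of a line bundle $L$. A step of the Harder--Narasimhan filtration of $N$ at which the slope drops by more than $\mu(L)$ is invariant. Take the first and the last such step, or $N$ itself if there is none.

For (3), suppose that almost all reductions of $N$ have a saturated Higgs subsheaf of slope greater than $c$. The direct images of these are saturated subsheaves of $f_*N$ with slope bounded below. By Grothendieck's lemma they are fixed. Their generic fiber defines a Higgs subsheaf over $\C$ of slope greater than $c$, a contradiction. Saturated invariant subsheaves of $C^{-1}N$ come from Higgs subsheaves, so (2) applies.
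\end{proof}

We have $\mu_{\max}(\cH^{-1}(E))<\beta$, since $E$ has no subobject of infinite slope. By Lemma \ref{lem:slopes}(3), $\hat E$ lies in $\cA$. After decreasing $\eta$, it satisfies both inequalities in \eqref{eq:margin}. Let $\hat m$ be the measure $m_s$ of the introduction, and set
\[
\hat\delta(u)=\int(t-u)_+\,d\hat m(t)=\max_{F\subset\hat E}\ \hat\ell_u(F).
\]
Choose $q$ such that $A$ and $B$ are quotients of $\OO(-q)^{\oplus N}$, $A$ is a saturated subsheaf of $\OO(q)^{\oplus N}$, and $B$ is a subbundle of $\OO(q)^{\oplus N}$.

\begin{lem}\label{lem:support}
The Harder--Narasimhan slopes of $\hat E$ lie in a fixed bounded interval.
\end{lem}

\begin{proof}
We first bound $\hat\delta(0)$. Let $M$ be the factorization attached to a subobject. Let its slope Harder--Narasimhan factors have ranks $r_i$ and rescaled slopes $\beta+x_i$. A subsheaf of $M$ is an extension of a subsheaf of $\hat B$ by a subsheaf of $\ker b$, so it has $\hat v_1\le C$. Dually, quotients of $M$ have $\hat v_1\ge-C$. Hence $\sum r_i|x_i|\le 2C$. Theorem \ref{thm:tilt}(1) and the Hodge index theorem give
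$2\hat\ell_0(M)\le\sum r_i(x_i^2+\epsilon/p^2-\alpha^2)$, which is bounded above.

It follows that $\int|t|\,d\hat m$ is bounded. Let $T$ be the first factor of $\hat E$, and assume that its slope is very large or infinite. Then $\hat v_1(T)<\eta$, so $T$ is a torsion sheaf by \eqref{eq:rank}. The group $\Hom(T,\hat E)$ embeds in $\Ext^1(T,\OO(pq))^{\oplus N}$. So $T$ has a nonzero map to $(\mathcal K/\OO)(pq)$, where $\mathcal K$ is the sheaf of rational functions. Its image lies in $\OO_Z(Z+pqH)$ for some divisor $Z$, with quotient of dimension at most one. By the Hodge index theorem the slope of this image is at most $q-\beta+v_1(E)/2$. The same bound then holds for $T$.

Similarly, a last factor of very negative slope is a pure torsion sheaf. It is a quotient of $\OO(-pq)^{\oplus N}$, so it contains some $\OO_Z(-pq)$. Its slope is therefore at least $-q-\beta-v_1(E)/2$.
\end{proof}

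\begin{lem}\label{lem:twist}
For each fixed vector bundle $V$ there is a constant $C$ such that $\Hom(F,G\otimes V)=0$ for all $F\in\cA(\ge u+C/p)$ and $G\in\cA(\le u)$.
\end{lem}

\begin{proof}
Embed $V$ as a subbundle of $\OO(k)^{\oplus N}$ with $k>0$. By \eqref{eq:negative}, applied to the quotient bundle, we may take $V=\OO(k)$. We may also assume that $F$ and $G$ are semistable, of slopes $t_1$ and $t_2$. If $t_1=\infty$, then $F$ is an extension of a sheaf $T$ of dimension at most one by $N[1]$, where $N$ is semistable with $\hat\mu(N)=\beta$. Here $\Hom(T(-k),G)=0$, and $\Hom(N[1],G(k))=0$ by \eqref{eq:margin}.

Otherwise put $\tau=k/p$, $x_1=t_1-\tau/2$, and $x_2=t_2+\tau/2$. In rescaled coordinates, the circles of Theorem \ref{thm:tilt}(3) for $F$ and $G(k)$ meet at $(\alpha',\beta+\xi)$, where
\[
\xi=-\frac{\tau x_2}{x_1-x_2},\qquad \alpha'^2=\alpha^2-\frac{2\tau x_1x_2}{x_1-x_2}+\tau\xi-\xi^2 .
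\]
The interval $[x_2,x_1]$ meets a fixed interval $[-c,c]$. So $|x_2|\le c+(x_1-x_2)$ and $x_1x_2\le c\,(c+x_1-x_2)$. For large $C$ the ratio $\tau/(x_1-x_2)$ is small, and hence $\alpha'\ge\alpha/2$. At this point both objects are semistable, and $F$ has the larger slope.
\end{proof}

\subsection{Pushing forward a factorization}

For an alteration $f$ and a sheaf $M$ on $Y$, Grothendieck--Riemann--Roch gives
\begin{equation}\label{eq:grr}
H\cdot\ch_2(f_*M)=H\cdot\ch_2(M)-\tfrac12H\cdot K_f\cdot c_1(M)+H\cdot\ch_2(R^1f_*M)+O(\rk M).
\end{equation}
The third term on the right is nonnegative, because $R^1f_*M$ has dimension at most one.

\begin{prop}\label{prop:push}
Let $f\colon Y\to X$ be fixed. Let $M$ be a torsion free sheaf of bounded rank on $Y^\circ$, with a factorization $f^*\hat A\to M\to f^*\hat B$ defined away from the exceptional divisors. Assume that $H\cdot L\cdot c_1(M)=O(p)$ for every fixed divisor $L$, and that
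\[
\hat\mu_{\max}(\ker b)\le\beta+O(1/p),\qquad\hat\mu_{\min}(\coker a)\ge\beta-O(1/p).
\]
Then $\hat\ell_u(M)-\ell_u(A)\le\hat\delta(u)+O(1/p)$.
\end{prop}

\begin{proof}
Let $e=\deg f$. Choose fixed maps $\OO(-k)^{\oplus e}\to f_*\OO_Y\to\OO(\Sigma-kH)^{\oplus e}$ whose composition is multiplication by the equation of a divisor $\Sigma$. For $P_0=(f_*M)^{\vee\vee}(k)$ they give maps
\[
\hat A^{\oplus e}\to P_0\to\hat B(\Sigma)^{\oplus e}.
\]
The preimage $P\subset P_0$ of $\hat B^{\oplus e}$ is a factorization for $\hat E^{\oplus e}$. The quotient $P_0/P$ embeds in a bounded number of copies of $\OO_\Sigma(\Sigma+pqH)$, so $\hat\ell_u(P_0/P)\le O(1/p)$. With \eqref{eq:grr} we get
\[
\hat\ell_u(P)\ge e\,\hat\ell_u(M)-O(1/p).
\]
By Lemma \ref{lem:slopes}(1), $P$ satisfies the same two slope conditions as $M$.

By Theorem \ref{thm:tilt}(1), a semistable sheaf with $\hat\mu=\beta+O(1/p)$ has $\hat\ell_u\le0$. Divide $P$ by the part of $\ker b$ with $\hat\mu>\beta$. Then pass to the kernel of the map onto the part of $\coker a$ with $\hat\mu\le\beta$. Neither step decreases $\hat\ell_u$. By Lemma \ref{lem:factorization} the result defines a subobject of $\hat E^{\oplus e}$, and every such subobject has $\hat\ell_u\le e\,\hat\delta(u)$.
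\end{proof}

Given a Higgs subobject of $E$, apply $C^{-1}$ to its reduction. By Lemma \ref{lem:slopes}(3), the result satisfies the hypotheses of Proposition \ref{prop:push}. Therefore
\begin{equation}\label{eq:easy}
\delta_E(u)\le\lim\hat\delta(u)\qquad\text{for all }u\in\R .
\end{equation}

\section{Lifting Frobenius destabilizers}\label{sec:lifting}

This section proves the opposite inequality.

\begin{thm}\label{thm:lift}
For every $u_0\in\R$ we have $\lim\hat\delta(u_0)\le\delta_E(u_0)$.
\end{thm}

We first outline the argument. We cut the Harder--Narasimhan filtration of $\hat E$ at a place where it has little mass. The factors next to the cut are then torsion sheaves on a fixed surface, and the resulting factorization carries a flat connection with poles on that surface. The maximality of the subobject forces this connection to have regular singularities and nilpotent $p$-curvature. On a ramified cover we round off its residues and apply the Cartier transform. Finally we lift to $\C$.

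\subsection{A meromorphic connection}

Fix $\gamma>0$. By the Hardy--Littlewood maximal inequality there is $u\in[u_0,u_0+\gamma]$, depending on $n$, such that
\begin{equation}\label{eq:maximal}
\hat m([u-h,u+h])\le C_\gamma h\quad\text{for all }h>0,\qquad\text{where }C_\gamma=8v_1(E)/\gamma .
\end{equation}
Let $0\to F\to\hat E\to G\to0$ be the sequence with $F\in\cA(>u)$ and $G\in\cA(\le u)$. Then
\begin{equation}\label{eq:start}
\hat\ell_u(F)=\hat\delta(u),\qquad \hat\ell_{u_0}(F)\ge\hat\delta(u_0)-\gamma\,v_1(E).
\end{equation}
Let $\hat A\xrightarrow{a}M\xrightarrow{b}\hat B$ be the associated reflexive factorization. Its rank $r$ is bounded by \eqref{eq:rank}. The numbers $\hat\mu_{\max}(M)$ and $\hat\mu_{\min}(M)$ are bounded, as in Lemma \ref{lem:support}. Moreover $\hat v_2(M)\ge-C$, since $\hat\ell_u(F)\ge0$. Applying Theorem \ref{thm:tilt}(1) to the slope Harder--Narasimhan factors $M_i$ of $M$ gives $H\cdot c_1(M_i)^2\ge-Cp^2$. By the Hodge index theorem,
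\begin{equation}\label{eq:c1}
H\cdot L\cdot c_1(M)=O(p)\qquad\text{for every fixed divisor }L .
\end{equation}

Choose $X^\circ$ so that $\hat A$ and $M$ are locally free on it. There $R\mathcal Hom(F,G)$ is the complex
\[
\mathcal C=\big[\mathcal End(M)\to\mathcal Hom(\hat A,M)\oplus\mathcal Hom(M,\hat B)\to\mathcal Hom(\hat A,\hat B)\big]
\]
in degrees $-1,0,1$. Since $\coker a=\cH^0(F)$ and $\ker b=\cH^{-1}(G)$, equation \eqref{eq:negative} reads:
\begin{equation}\label{eq:rigid}
\text{if $V$ is a fixed bundle and }\varphi\colon M\to M\otimes V\text{ has }\varphi a=0\text{ and }b\varphi=0,\text{ then }\varphi=0 .
\end{equation}

\begin{lem}\label{lem:kill}
For each fixed vector bundle $V$ there is a fixed effective divisor $S$ such that the map $\mathbb H^0(X^\circ,\mathcal C\otimes V)\to\mathbb H^0(X^\circ,\mathcal C\otimes V(S))$ is zero.
\end{lem}

\begin{proof}
Take $C$ from Lemma \ref{lem:twist}. Let $F_1\subset F$ be the part with slopes at least $u+C/p$, and put $W=F/F_1$. By \eqref{eq:maximal}, $\hat v_1(W)=O(1/p)$. By \eqref{eq:rank}, $W$ is a torsion sheaf. It is zero or pure of dimension two, so it is annihilated by the equation of its fundamental cycle $S$. The degree of $S$ is $pH^3\hat v_1(W)=O(1)$. Thus $S$ is fixed.

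Let $\kappa\colon F\to G\otimes V$ be a morphism on $X^\circ$. Since $M$ is reflexive, the local cohomology of $G\otimes V$ along $X\setminus X^\circ$ starts in degree one. The obstruction to extending $\kappa$ is therefore a map from $\cH^0(F)$ to a sheaf supported at points. Hence $\kappa$ extends to a subobject $F'\subset F$ with $F/F'$ of finite length. The object $F'\cap F_1$ has the same Harder--Narasimhan slopes as $F_1$. By Lemma \ref{lem:twist}, $\kappa$ factors through the subsheaf $F'/(F'\cap F_1)$ of $W$.
\end{proof}

\begin{lem}\label{lem:connection}
There are a fixed divisor $S$ and a flat connection $\nabla\colon M\to M\otimes\Omega_X(S)$ on $X^\circ$ such that $a$ and $b$ are horizontal for the canonical connections on $\hat A$ and $\hat B$.
\end{lem}

\begin{proof}
Choose connections $\nabla_i$ on $M$ over the members of an affine cover. The map $ba$ is horizontal. So the sections $\nabla_j-\nabla_i$, $\nabla_i(a)$, and $\nabla_i(b)$ form, with the usual signs, a \v Cech $0$-cocycle of $\mathcal C\otimes\Omega_X$. By Lemma \ref{lem:kill} it is a coboundary in $\mathcal C\otimes\Omega_X(S)$. Correcting the $\nabla_i$ accordingly gives $\nabla$. The curvature is a map $M\to M\otimes\Omega^2_X(2S)$, and it vanishes by \eqref{eq:rigid}.
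\end{proof}

\subsection{Regular singularities}

Let $\sigma\colon\tilde X\to X$ be a fixed log resolution of $S$. Let $D=\sum D_i$ be the union of $\sigma^{-1}(S)$ and the exceptional divisors, and let $\Theta=T_{\tilde X}(-\log D)$. On $\tilde X^\circ$ define
\[
\Lambda_0=\sigma^*M,\qquad\Lambda_{j+1}=\Lambda_j+\nabla_\Theta\Lambda_j,\qquad\gr_j=\Lambda_j/\Lambda_{j-1}\quad(j\ge1).
\]
Each $\Lambda_j$ is a factorization, because $b$ is horizontal. The sum $\bigoplus\gr_j$ is a graded module over $\operatorname{Sym}\Theta$ generated by $\gr_1$, so it is annihilated by the equation of $\sigma^*S$. Because $a$ is horizontal, $\gr_j$ is a quotient of $\Theta^{\otimes j}\otimes\sigma^*\coker a$.

At the generic point of $D_i$ choose fixed coordinates $z,y_1,y_2$, where $z$ defines $D_i$. Put $\partial_0=z\,\partial/\partial z$ and $\partial_k=\partial/\partial y_k$. The class of $\partial_0$ is the canonical global section of $\Theta|_{D_i}$. The first part of the next lemma is Katz's argument for the Fuchs criterion \cite[Section 11]{Kat}.

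\begin{lem}\label{lem:local}
At the generic point of $D_i$ the following hold.
\begin{enumerate}
\item Either $\Lambda_{3r}$ is stable under $\nabla_\Theta$, or $\gr_j\ne0$ for all $j$.
\item There is a constant $j_0$ such that $\partial_0\colon\gr_j\to\gr_{j+1}$ is surjective for all $j\ge j_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $O$ be the local ring. We write $\partial_k$ also for $\nabla_{\partial_k}$.

(1) Assume that some $\gr_j$ vanishes, so that all $\Lambda_j$ lie in one lattice. Let $\partial$ be one of the $\partial_k$, let $x$ lie in this lattice, and let $\partial^sx=\sum_{l<s}c_l\,\partial^lx$ be the shortest relation. We claim that all $c_l$ lie in $O$. Otherwise $\rho=\max_l(-\operatorname{ord}c_l)/(s-l)$ is positive. Declare the vectors $\partial^lx$, for $l<s$, to be orthogonal of valuation $-l\rho$. Then $\partial$ lowers valuations by at most $\rho$, and acts on the associated graded module by a companion matrix that is not nilpotent. So the iterates of $x$ are unbounded, a contradiction. Since the $\partial_k$ commute, the claim lets us reduce each exponent in a monomial $\partial_0^{l_0}\partial_1^{l_1}\partial_2^{l_2}x$ to less than $r$.

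(2) It suffices to prove surjectivity for one constant $j=j_0\geq 1$, because the graded module is generated in degree one. This condition involves the connection matrices only modulo a bounded power of $z$, and their pole order is bounded. We may therefore replace $O$ by the $z$-adic completion of the ultraproduct of the rings $O$. This ring is $\kappa[[z]]$, where $\kappa=\ker\partial_0$ is a field of characteristic zero.

We may also pass to a finite extension. The Levelt--Turrittin theorem \cite{Lev} for $\partial_0$ then decomposes the generic fiber as $\bigoplus V_g$. The indices $g$ are distinct polynomials without constant term in a negative fractional power of $z$. On $V_g$, the operator $\partial_0-\partial_0(g)$ has a constant matrix $P$ in a suitable basis, and no two eigenvalues of $P$ differ by a nonzero element of the value group. The off-diagonal blocks of $\partial_k$ are linear and commute with $\partial_0$, so they vanish. The matrix $P_k$ of $\partial_k-\partial_k(g)$ satisfies $\partial_0P_k+[P,P_k]=\partial_kP$, so it is constant as well.

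Thus there is a lattice $L=\bigoplus L_g\supset\Lambda_0$ with $L_g$ stable under all $\partial_k-\partial_k(g)$. The operators of order at most $j$, applied to $L$, generate $\bigoplus z^{-j\rho_g}L_g$, where $\rho_g\geq 0$ is the pole order of $g$. On the graded module of this filtration $\partial_0$ is surjective. So its characteristic variety meets $\{\partial_0=0\}$ only in the zero section. This variety contains the characteristic variety of the submodule generated by $\Lambda_0$, which is the support of $\Lambda_0\oplus\bigoplus\gr_j$. Hence $\partial_0$ is surjective on $\gr_j$ in large degree.
\end{proof}

\begin{lem}\label{lem:cost}
There is a constant $C$ with $\hat\ell_u(\Lambda_j)\ge\hat\ell_u(M)-Cj/p^2$ for all $j\ge0$.
\end{lem}

\begin{proof}
Choose divisors $0=Z_0<Z_1<\dots<Z_m=\sigma^*S$ whose successive differences are prime. Filter $\gr_j$ by the images of $\gr_j(-Z_k)$. Each piece $P$ of this filtration is a sheaf of bounded rank on some $D_i$. We must show that $\hat\ell_u(P)\ge-C/p^2$.

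Multiplication by the global section $\partial_0$ of $\Theta|_{D_i}$ maps the piece in degree $j$ to the piece in degree $j+1$. It is generically surjective for $j\ge j_0$. So, for every $j$, the sheaf $P$ receives a generically surjective map from $V\otimes\sigma^*\coker a$, where $V$ belongs to a fixed finite set of bundles. Twisting $P$ by a fixed line bundle changes $\hat\ell_u$ by $O(1/p^2)$, and sheaves of dimension at most one have $\hat\ell_u\ge0$. We may therefore assume that $P$ is a quotient of $\sigma^*(\coker a)^{\oplus N}$.

If $\sigma(D_i)$ is a point, then $\hat\ell_u(P)=0$. If it is a curve, then $\hat v_1(P)=0$, and $P$ is globally generated on the general fiber of $D_i\to\sigma(D_i)$. Hence $H\cdot\ch_2(P)\ge-C$.

Otherwise $D_i$ is birational to its image. Let $T$ be the image of $(\coker a)^{\oplus N}\to\sigma_*P$. It has bounded degree, so by \eqref{eq:margin} the kernel of this map still has $\hat\mu_{\min}>\beta$. Thus $T$ is a quotient of $F^{\oplus N}$ in $\cA$, and $\hat\ell_u(T)\ge0$. The sheaf $\sigma_*P/T$ has dimension at most one, and $R^1\sigma_*P$ has finite length. We conclude by \eqref{eq:grr}.
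\end{proof}

\begin{prop}\label{prop:regular}
The connection $\nabla$ has logarithmic poles on $\tilde M:=\Lambda_{3r}^{\vee\vee}$, and $\hat\ell_{u_0}(\tilde M)\ge\hat\ell_{u_0}(M)-O(1/p)$.
\end{prop}

\begin{proof}
The inequality follows from Lemma \ref{lem:cost}. Suppose that the second alternative of Lemma \ref{lem:local}(1) holds along some $D_i$ that meets $\tilde X^\circ$. Fix a small $c>0$ and put $j=\lfloor cp\rfloor$. Then
\[
c_1(\Lambda_j)=\sigma^*c_1(M)+\sum_k n_kD_k,\qquad 0\le n_k\le Cj,\qquad n_i\ge j .
\]
We have $\Lambda_0\subset\Lambda_j\subset\Lambda_0(j\sigma^*S)$. By \eqref{eq:margin} and \eqref{eq:c1}, Proposition \ref{prop:push} applies to $\Lambda_j$ if $c$ is small enough. Lemma \ref{lem:cost} and \eqref{eq:start} give
\begin{equation}\label{eq:optimal}
\hat\ell_u(\Lambda_j)-\ell_u(A)\ge\hat\delta(u)-O(1/p).
\end{equation}

Assume first that $D_i$ can be chosen non-exceptional. Then $\hat v_1(\Lambda_j)\ge\hat v_1(M)+c'$ for a constant $c'>0$. For a constant $h>0$, Proposition \ref{prop:push} at $u-h$ gives
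\[
\hat\delta(u-h)\ge\hat\delta(u)+h\,\hat v_1(F)+hc'-O(1/p).
\]
But \eqref{eq:maximal} gives $\hat\delta(u-h)\le\hat\delta(u)+h\,\hat v_1(F)+C_\gamma h^2$. This is a contradiction for $h<c'/C_\gamma$.

In the remaining case the non-exceptional $n_k$ are bounded. Let $Z=\sum\lfloor n_k/r\rfloor D_k$, summed over the divisors that are contracted to curves. The form $H\cdot Z^2$ is negative definite on their span. Hence
\[
H\cdot\ch_2(\Lambda_j(-Z))-H\cdot\ch_2(\Lambda_j)=-\tfrac r2H\cdot Z^2+O(p)\ge c''p^2
\]
for a constant $c''>0$. Proposition \ref{prop:push} applies to $\Lambda_j(-Z)$ as well, and this contradicts \eqref{eq:optimal}.
\end{proof}

\subsection{Nilpotence of the $p$-curvature}

Rigid connections are known to have nilpotent $p$-curvature \cite{EG}. Our next result is in the same spirit, with Lemma \ref{lem:kill} providing the rigidity.

\begin{prop}\label{prop:nilpotent}
The $p$-curvature $\psi\colon\tilde M\to\tilde M\otimes\Fr^*\Omega_{\tilde X}(\log D)$ is nilpotent. The eigenvalues of the residues of $\nabla$ lie in $\F_p$.
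\end{prop}

\begin{proof}
Lift $(\tilde X,D)$ to $W_2(k_n)$, and choose logarithmic lifts of Frobenius on an affine cover. By \cite{DI} (see \cite[Sections 9--10]{EV}) they give maps
\[
\zeta_i\colon\Fr^*\Omega(\log D)\to\Omega(\log D),\qquad h_{ij}\colon\Fr^*\Omega(\log D)\to\OO .
\]
The $h_{ij}$ form a cocycle with $\nabla h_{ij}=\zeta_j-\zeta_i$, and each $\zeta_i$ induces the inverse Cartier isomorphism.

The map $\psi$ is horizontal, and $\psi a=0$, $b\psi=0$. So $h_{ij}(\psi)$ defines a class in
\[
\mathbb H^0\big(\tilde X^\circ,\sigma^*(\mathcal C(3rS))\big)=\mathbb H^0\big(X^\circ,\mathcal C(3rS)\big).
\]
By Lemma \ref{lem:kill}, we can write $h_{ij}(\psi)=\varphi_j-\varphi_i$. Here the $\varphi_i$ are endomorphisms of $\sigma^*M$ with poles bounded by a fixed divisor, and $\varphi_ia=0$, $b\varphi_i=0$. The forms $\zeta_i(\psi)-\nabla\varphi_i$ glue to a map $M\to M\otimes\Omega_X(S')$ with $S'$ fixed. This map vanishes by \eqref{eq:rigid}. So $\zeta_i(\psi)=\nabla\varphi_i$.

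Let $\xi$ be a rational vector field and $l\ge1$. The section $\tr(\psi(\xi)^{l-1}\psi)$ of $\Fr^*\Omega$ is horizontal, so it equals $\Fr^*\omega$ for a rational form $\omega$. Now
\[
\zeta_i(\Fr^*\omega)=\tr\big(\psi(\xi)^{l-1}\nabla\varphi_i\big)=d\tr\big(\psi(\xi)^{l-1}\varphi_i\big)
\]
is exact. By the Cartier isomorphism $\omega=0$. Hence $\tr\psi(\xi)^l=0$ for all $l$. Since $r<p$, the commuting operators $\psi(\xi)$ are nilpotent. Finally, if $\varrho$ is the residue along $D_i$, then $\varrho^p-\varrho=\psi(\partial_0)|_{D_i}$ is nilpotent.
\end{proof}

\subsection{Rounding off the residues}

Fix a large integer $N$. Let $g\colon Y\to\tilde X$ be a fixed Kawamata cover \cite[Proposition 4.1.12]{Laz}. Thus $g^*D_i=ND_i'$, and $D'=\sum D_i'$ has simple normal crossings. Put $f=\sigma g$. The following averaging argument is modeled on the formula for the parabolic Chern character in \cite{IS}.

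\begin{lem}\label{lem:round}
On $Y^\circ$ there is a horizontal factorization $f^*\hat A\to M'\to f^*\hat B$ by a logarithmic connection with nilpotent residues, such that
\[
g^*\tilde M(-pD')\subset M'\subset g^*\tilde M(pD')\qquad\text{and}\qquad\hat\ell_{u_0}(M')\ge\hat\ell_{u_0}(\tilde M)-C/N .
\]
The constant $C$ does not depend on $N$.
\end{lem}

\begin{proof}
Let $P$ be a logarithmic connection whose residues have eigenvalues in $\F_p$. Write $P|_{D_i'}=\bigoplus_cV_{i,c}$ for the generalized eigenbundles. The preimage $P'\subset P(D_i')$ of $V_{i,c}(D_i')$ is again a logarithmic connection. Its eigenvalue $c$ along $D'_i$ has become $c-1$, and all other eigenvalues are unchanged. Moreover,
\[
H\cdot\ch_2(P')-H\cdot\ch_2(P)=H\cdot c_1(V_{i,c})+\tfrac12\rk V_{i,c}\;H\cdot D_i'^2 .
\]
Apart from the merging of two eigenbundles, this step changes the $H$-degree of each eigenbundle on $D_k'$ by at most $r\,|H\cdot D_i'\cdot D_k'|$. The step is functorial for horizontal maps.

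For $0\le\tau<p$, start from $g^*\tilde M(-\tau D')$. Perform the step for each $i$ and for $c=p-1,\dots,1$, in this order. The result $M_\tau$ has nilpotent residues. The same procedure takes $f^*\hat A$ and $f^*\hat B$ back to themselves, so $M_\tau$ is a factorization.

Now let $V_{i,c}$ denote the eigenbundles of $g^*\tilde M$, and let $\langle c\rangle\in[0,p-1]$ be the representative of $c\in\F_p$. Adding up the steps gives
\[
H\cdot\ch_2(M_\tau)-H\cdot\ch_2(g^*\tilde M)=\sum_{i,c}\big(\langle c+\tau\rangle-\tau\big)\,H\cdot c_1(V_{i,c})+O\Big(p^2\sum_{i,k}|H\cdot D_i'\cdot D_k'|\Big),
\]
where the implied constant depends only on $r$. The first sum averages to zero over $\tau$. Choose $\tau$ making it nonnegative, and put $M'=M_\tau$. We have $H\cdot D_i'\cdot D_k'=N^{-2}\deg(g)\,H\cdot D_i\cdot D_k$, and $\hat v_1$ changes by $O(1/N)$. This gives the inequality.
\end{proof}

Let $(\mathcal M,\theta)$ be the Higgs bundle with $C^{-1}\mathcal M=M'$, given by Theorem \ref{thm:cartier}. It comes with Higgs morphisms $f^*A\to\mathcal M\to f^*B$, and $v_i(\mathcal M)=\hat v_i(M')$ for $i\le2$. The passage from $M$ to $M'$ changes the rescaled slopes of $\ker b$ and $\coker a$ by $O(1/p)+O(1/N)$. So, by \eqref{eq:margin}, $\mathcal M$ satisfies the slope conditions of Definition \ref{def:universal} when $N$ is large. By Lemma \ref{lem:slopes}(2), $\mu_{\max}(\mathcal M)$ and $\mu_{\min}(\mathcal M)$ are bounded. Also $H\cdot\ch_2(\mathcal M)\ge-C$.

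\subsection{Back to characteristic zero}

The sheaves $\mathcal M$ need not form a bounded family, because $H$ is not ample on $Y$. We modify them along the exceptional divisors.

\begin{lem}\label{lem:bounded}
There is a Higgs subobject $[f^*A\to\mathcal M_0]$ of $E$ over $\C$ with $\ell_{u_0}(\mathcal M_0)\ge\ell_{u_0}(\mathcal M)$.
\end{lem}

\begin{proof}
Extend $\mathcal M$ to a reflexive sheaf on $Y$. For a fixed line bundle $L$, the sheaf $f_*(\mathcal M\otimes L)$ has bounded rank and slopes. By Theorem \ref{thm:tilt}(1), $H\cdot\ch_2$ is bounded above for this sheaf and for its double dual. Apply \eqref{eq:grr} to the twists of $\mathcal M$ by $L$ and by $\omega_f\otimes L^{-1}$. The term $H\cdot c_1(\mathcal M)\cdot(L-\frac12K_f)$ occurs in the two formulas with opposite signs. Hence all terms in both formulas are bounded. In particular, $R^1f_*\mathcal M$ has bounded length at the generic point $y$ of every curve in $X$.

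Take $L$ very ample, and use two of its sections to map the fiber $Y_y$ finitely to $\P^1$. The direct image of $\mathcal M|_{Y_y}$ has bounded $h^1$, so its $H^1$ vanishes after a bounded twist. Thus there is a constant $j$ such that $R^1f_*(\mathcal M\otimes L^{j-1})$ has finite support. By relative Castelnuovo--Mumford regularity, $\mathcal M\otimes L^j$ is relatively globally generated over some $X^\circ$.

The reflexive sheaves $\mathcal G=f_*(\mathcal M\otimes L^j)^{\vee\vee}$ have bounded rank, slopes, and $H\cdot\ch_2$. As in \eqref{eq:c1}, $H\cdot K_X\cdot c_1(\mathcal G)$ is bounded too. They form a bounded family by \cite[Theorem 4.4]{Lan04}. So $\mathcal G$ is fixed, together with its $f_*\OO_Y$-module structure. Define a fixed sheaf $\mathcal N$ by letting $\mathcal N\otimes L^j$ be the reflexive hull of the $\OO_Y$-module generated by $\mathcal G$ in its generic fiber. The quotient of $\mathcal G$ by $f_*(\mathcal M\otimes L^j)$ has bounded length along curves, and vanishes where $f$ is finite. Therefore, on $Y^\circ$,
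\[
\mathcal N(-Z)\subset\mathcal M\subset\mathcal N
\]
for a fixed effective divisor $Z$ whose components are contracted to curves.

Regard $a$, $b$, $\theta$ as rational maps for $\mathcal N$. Each is a section of $(f_*\mathcal V)^{\vee\vee}$ for a fixed reflexive sheaf $\mathcal V$, so each is fixed. Over $\C$ they satisfy $ba=f^*d$, $\theta a=0$, $b\theta=0$, $\theta\wedge\theta=0$, and nilpotence. They also satisfy the slope conditions of Definition \ref{def:universal}, since a violating subsheaf or quotient could be reduced modulo $p$.

It remains to choose a sheaf between $\mathcal N(-Z)$ and $\mathcal N$. A general pencil in $|H|$ defines a morphism $Z\to\P^1$. Let $Y_K$ be the generic member of the pencil, a surface over $K=\C(\P^1)$. Up to shrinking $X^\circ$, intermediate sheaves correspond to intermediate sheaves on $Y_K$, and $H\cdot\ch_2$ becomes $\ch_2$. Call such a sheaf \emph{good} if $a$, $b$, and $\theta$ are regular for it. The good sheaves with the same $c_1$ and $\ch_2$ as $\mathcal M$ are parametrized by a constructible subset of a Quot scheme of finite type over $K$. Almost all of its reductions are nonempty, so it has a point over $\overline K$.

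Good sheaves over $\overline K$ are closed under sums and intersections, and
\[
\ch_2(P+P')+\ch_2(P\cap P')=\ch_2(P)+\ch_2(P').
\]
The values of $\ch_2$ are discrete and bounded above. So the good sheaves with maximal $\ch_2$ are closed under sums, and there is a largest one. It is Galois invariant and descends to $K$. It defines the required $\mathcal M_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
By \eqref{eq:start}, Proposition \ref{prop:regular}, and Lemmas \ref{lem:round} and \ref{lem:bounded},
\[
\delta_E(u_0)\ge\lim\hat\delta(u_0)-\gamma\,v_1(E)-C/N .
\]
Let $N\to\infty$, and then $\gamma\to0$.
\end{proof}

\section{The main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:frobenius}]
By \eqref{eq:easy} and Theorem \ref{thm:lift}, $\lim\hat\delta(u)=\delta_E(u)$ for every nonprincipal ultrafilter. So $\hat\delta(u)$ converges to $\delta_E(u)$. The measures $\hat m=\hat\delta''$ have mass $v_1(E)$ and barycenter $\nu_{\alpha,\beta}(E)$. Their supports are uniformly bounded by Lemma \ref{lem:support}. Hence they converge weakly to the measure $m_E=\delta_E''$, which has the same mass and barycenter. This also proves the first part of Theorem \ref{thm:measure}.
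\end{proof}

To bound $\ch_3$ we push forward to $\P^3$. Fix a finite morphism $\pi\colon X\to\P^3$ with $\pi^*\OO(1)=\OO(H)$, and let $e$ be its degree. We use the rescaled notation on $\P^3$ too, with heart $\cA_\P$. Lemma \ref{lem:twist} holds there as well.

\begin{lem}\label{lem:projection}
Let $G\in\cA$ be semistable, with slope $t$ in a fixed bounded interval. Then $\pi_*G$ lies in $\cA_\P$, and all its Harder--Narasimhan slopes are $t+O(1/p)$, uniformly in $G$.
\end{lem}

\begin{proof}
We first claim that, for a large constant $C$,
\begin{equation}\label{eq:pull}
\pi^*\cA_\P(\ge u+C/p)\subset\cA(>u),\qquad\pi^*\cA_\P(\le u-C/p)\subset\cA(\le u).
\end{equation}
Let $P\in\cA_\P(\ge u+C/p)$. By Lemma \ref{lem:slopes}(1), $\pi^*P\in\cA$. Take the sequence $0\to P'\to\pi^*P\to P''\to0$ with $P'\in\cA(>u)$ and $P''\in\cA(\le u)$. Consider the functor
\[
\Phi=\pi_*\big(-\otimes(\OO\oplus\omega_\pi)(-k)\big).
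\]
For a large constant $k$, it does not increase $\mu_{\max}$, and it lowers $\mu_{\min}$ by a bounded amount. By \eqref{eq:margin}, it sends the three terms into $\cA_\P$. So $\Phi(P'')$ is a quotient of $\Phi(\pi^*P)=P\otimes V$, where $V$ is a fixed bundle. Lemma \ref{lem:twist} gives $\Phi(P'')\in\cA_\P(>u')$ for $u'=u+(C-C_1)/p$.

The object $P''$ satisfies \eqref{eq:rank}. The class $\ch(\OO\oplus\omega_\pi)\operatorname{td}(\pi)$ has no term of degree one. So Grothendieck--Riemann--Roch gives
\[
0\le\hat\ell_{u'}(\Phi(P''))\le2e\Big(\hat\ell_u(P'')-\frac{C-C_1-C_2}{p}\,\hat v_1(P'')\Big),
\]
with $C_1$ and $C_2$ independent of $C$. Since $\hat\ell_u(P'')\le0$, we get $P''=0$ when $C>C_1+C_2$.

For the second inclusion, replace $-k$ by $k$. Then $\Phi(P')$ is a subobject of $P\otimes V$, the object $P'$ satisfies \eqref{eq:rank}, and the same computation with the inequalities reversed gives $P'=0$.

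Now $\pi_*G\in\cA_\P$ by \eqref{eq:margin} and Lemma \ref{lem:slopes}(1). We have $\Hom(P,\pi_*G)=\Hom(\pi^*P,G)$ and $\Hom(\pi_*G,P)=\Hom(G,\pi^*P\otimes\omega_\pi)$. The bounds on the slopes follow from \eqref{eq:pull} and Lemma \ref{lem:twist}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:measure}]
Apply Lemma \ref{lem:projection} to the Harder--Narasimhan factors of $\hat E$. This exhibits $\pi_*\hat E$ as an iterated extension of semistable objects $P_i$ on $\P^3$, with bounded slopes $t_i$. By \eqref{eq:rank}, each factor $G$ of $\hat E$ has $\hat v_1(\pi_*G)=(e+O(1/p))\,\hat v_1(G)$. So, by Theorem \ref{thm:frobenius}, the measure with mass $\hat v_1(P_i)/e$ at $t_i$ converges to $m_E$. Grothendieck--Riemann--Roch gives
\[
\frac1e\sum_i\hat v_l(P_i)=v_l(E)+O(1/p)\qquad(0\le l\le3).
\]

For a class of finite slope $t$, the inequality $Q_{\alpha,\beta}\ge0$ is equivalent to
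\begin{equation}\label{eq:linear}
v_3\le\Big(\frac{\alpha^2}{6}+\frac{2t^2}{3}\Big)v_1+\frac{\alpha^2t}{3}\,v_0 ,
\end{equation}
and the inequality $v_1^2\ge2v_0v_2$ is equivalent to
\begin{equation}\label{eq:bog}
|\alpha^2v_0+t\,v_1|\le\sqrt{\alpha^2+t^2}\;v_1 .
\end{equation}
By Theorem \ref{thm:P3}, both hold for $\hat v(P_i)$ with $t=t_i$. Together they give
\[
\hat v_3(P_i)\le\Big(\frac{\alpha^2}{6}+\frac{t_i^2+|t_i|\sqrt{\alpha^2+t_i^2}}{3}\Big)\hat v_1(P_i).
\]
Summing over $i$ and passing to the limit proves Theorem \ref{thm:measure}.

Now let $E$ be universally semistable of slope $t$. Then $m_E$ is supported in $(-\infty,t]$ and has barycenter $t$, so it is concentrated at $t$. By \eqref{eq:bog}, $|\hat v_0(P_i)|\le C\,\hat v_1(P_i)$, and hence $\sum(t_i-t)\,\hat v_0(P_i)\to0$. Summing \eqref{eq:linear} over the $P_i$ and passing to the limit gives \eqref{eq:linear} for $E$. This is Theorem \ref{thm:main}.
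\end{proof}

\section{Examples}\label{sec:examples}

\begin{prop}\label{prop:homogeneous}
If $T_X$ is globally generated, then $\delta_E$ is computed by the ordinary subobjects of $E$. In particular, semistable objects of finite slope are universally semistable.
\end{prop}

\begin{proof}
Run the argument of Section \ref{sec:lifting} with $u=u_0$. Now $\Omega_X$ is a subbundle of a trivial bundle, so we can take $C=0$ in Lemma \ref{lem:twist} for $F\in\cA(>u)$. Hence $S=0$ in Lemma \ref{lem:connection}. The bundle $\Fr^*\Omega_X$ also embeds in a trivial bundle, so the $p$-curvature vanishes by \eqref{eq:rigid}. The factorization $M$ therefore descends along Frobenius. By Lemma \ref{lem:bounded} with $Y=X$, it comes from a subobject of $E$.
\end{proof}

Thus Theorem \ref{thm:main} contains the known case of abelian threefolds \cite{BMS}, and the cases $\P^1\times\P^2$ and $\P^1\times\P^1\times\P^1$ of \cite{BMSZ}. Universal semistability is preserved by finite pull-back, directly from the definition. So on an arbitrary threefold, the pull-backs of semistable objects of finite slope along $\pi\colon X\to\P^3$ are universally semistable.

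The last two examples show the two ways in which a Higgs subobject can differ from an ordinary one.

\begin{ex}
Let $X$ be the blow-up of $\P^3$ in a point, with hyperplane class $h$, exceptional divisor $e$, and $H=2h-e$. Schmidt \cite{Sch17} showed that $\OO(h)$ violates the original conjecture. On the hyperbola $\nu_{\alpha,\beta}(\OO(h))=0$ one computes
\[
\ch_3^\beta(\OO(h))-\frac{\alpha^2}{6}H^2\cdot\ch_1^\beta(\OO(h))=\frac{4\beta-1}{42}.
\]
Take a Kawamata cover with $f^*e=Ne'$. For large $N$, the line bundle $f^*\OO(h)(-e')$ is a Higgs subobject with $\theta=0$. The quotient has slope $-\beta+\frac{1}{2N}$. So $\OO(h)$ is not universally semistable on the part $\beta>0$ of the hyperbola, which contains the range $\beta>\frac14$ where the inequality fails.
\end{ex}

\begin{ex}
Let $X$ be a smooth compact quotient of the complex $3$-ball, with $H=K_X$, and let $E=\Omega_X$. Let $M=\Omega_X\oplus\OO_X$, with the Higgs field given by the identity map $\Omega_X\to\OO_X\otimes\Omega_X$. This Higgs bundle is stable \cite{Sim}, and $\ch(M)=4e^{H/4}$. For $0<\beta<\frac14$, the projection $M\to\Omega_X$ makes $M$ a Higgs subobject of $E$ on $X$ itself, with quotient $\OO_X[1]$. It destabilizes $E$ exactly when $\alpha^2+\beta(\beta-\frac14)<0$. On the other hand,
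\[
Q_{\alpha,\beta}(\Omega_X)=\tfrac14\Big(\alpha^2+\beta\big(\beta-\tfrac14\big)\Big).
\]
So this Higgs subobject appears precisely on the wall where Theorem \ref{thm:main} requires one.
\end{ex}

\end{document}
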